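\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\scalar}[2]{\langle #1, #2\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\spec}{sp}

\begin{document}
\title[Soliton resolution]{Soliton resolution for a nonlinear oscillator interacting with a Schr\"odinger field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation coupled to a nonlinear oscillator, either at a point of the line or through a form factor in any dimension.
For polynomial, saturable and power nonlinearities, we show that the only solutions that emit no radiation are solitary waves.
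It follows that every bounded finite-energy solution resolves into a solitary wave and a free wave, with no smallness or spectral assumption.
The conclusion fails for some smooth, strictly increasing nonlinearities.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of a Schr\"odinger field that is linear except for its coupling to one nonlinear oscillator.
The system is Hamiltonian, so the oscillator can settle down only by sending radiation to infinity.
The question is whether it always does.

The field at time $t$ is a function $\psi_t \in H^1(\R^d)$, and it obeys
\begin{equation} \label{eq.main}
i \dot\psi_t = -\Delta \psi_t - g(|q(t)|^2)\, q(t)\, \rho , \qquad q(t) = \scalar{\psi_t}{\rho} .
\end{equation}
The real function $g$ describes the oscillator, and $\rho$ describes the coupling.
We treat two cases.
\begin{itemize}
\item[(P)] \emph{Point coupling}: $d = 1$ and $\rho = \delta$, so that $q(t) = \psi_t(0)$.
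\item[(E)] \emph{Extended coupling}: $d \geq 1$, $\rho \in C_c^\infty(\R^d)$ is real, and $\hat\rho$ does not vanish identically on any sphere $|\xi| = r > 0$.
\end{itemize}
Case (P) is the Schr\"odinger equation with a concentrated nonlinearity \cite{AT}.
It is the limit of ordinary nonlinear Schr\"odinger equations as the support of the nonlinearity shrinks to a point \cite{CFNT}.
Case (E) is known as a mean-field interaction \cite{KK09}.

Equation \eqref{eq.main} has solitary waves $\psi_t = e^{i\nu t}\phi$, among which we count $\psi \equiv 0$.
The soliton resolution conjecture (see, e.g., \cite{Soffer}) predicts that these waves and free radiation account for all bounded solutions at large times.
Its local form is called global attraction to solitary waves.
A.~I.~Komech and A.~A.~Komech proved global attraction for both types of coupling, with polynomial $g$, when the field obeys the Klein--Gordon equation \cite{KK07, KK09}.
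For the Schr\"odinger field the problem has, to our knowledge, remained open, even for a point coupling and polynomial $g$; see the survey \cite{KKo}.

The reason is the size of the spectral gap.
A Klein--Gordon field radiates at all frequencies outside a bounded interval.
A solution that does not radiate thus has compact time spectrum, and the Titchmarsh convolution theorem reduces this spectrum to a point.
For the Schr\"odinger field the gap is a half-line, which has room for infinitely many harmonics.

We solve this problem here.
The two theorems below are special cases of the results in Section \ref{sec.results}, and their proofs are outlined in Sections \ref{sec.rig_intro} and \ref{sec.res_intro}.

\begin{thm}[Nonradiating solutions] \label{thm.rig0}
Assume (P) or (E), and let $g$ be a nonconstant polynomial or a power $\pm s^\alpha$, $\alpha > 0$.
Suppose that a solution of \eqref{eq.main} is bounded in $H^1$ for $t \in \R$ and contains only time frequencies $e^{i\nu t}$ with $\nu \geq 0$.
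Then it is a solitary wave.
\end{thm}

\begin{thm}[Soliton resolution] \label{thm.res0}
Let $\rho$ and $g$ be as in Theorem \ref{thm.rig0}.
In case (P), assume also that $\limsup_{s\to\infty} g(s)/s \leq 0$.
Then, for every $\psi_0 \in H^1(\R^d)$, there are a solitary wave $e^{i\nu t}\phi$, a phase $\theta(t)$, and $\psi_+ \in H^1(\R^d)$ such that
\[ \psi_t = e^{i\theta(t)} \phi + e^{it\Delta}\psi_+ + R_t , \qquad \lim_{t \to \infty} \| \nabla R_t \|_{L^2} = 0 . \]
If $d \geq 5$, then $R_t \to 0$ in $H^1(\R^d)$.
\end{thm}

Thus each solution selects a single orbit of solitary waves and converges to it in $H^1_{\mathrm{loc}}$.
The rest of its energy leaves as a free wave.
For the Klein--Gordon models, the selection of a single orbit is listed as open in \cite{KKo}.

Earlier asymptotic results for point nonlinearities restrict the initial data.
Solitary waves were shown to be asymptotically stable in weighted spaces, under spectral conditions on the linearization, in \cite{BKKS, KKS, ANO}.
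Scattering below the ground state for supercritical powers was proved in \cite{AFH}.
For nonlinear Schr\"odinger equations with large data, soliton resolution is known in the integrable case \cite{BJM}.
In high dimensions, Tao \cite{Tao} split bounded radial solutions into a free wave and an asymptotically compact part, but the compact part was not identified.
The result closest to Theorem \ref{thm.rig0} is due to Comech \cite{Comech}, who showed for certain algebraic nonlinearities that solutions with \emph{compact} time spectrum are solitary waves.

Our approach shares some features with the analysis by Egli, Fr\"ohlich, Gang, Shao and Sigal of a particle in a Bose gas \cite{EFGSS}.
They eliminate the field and study the resulting Volterra equation by Fourier transformation in time and analytic continuation to a half-plane.
The decisive fact \cite[Lemma 5.4]{EFGSS} is that a nonvanishing form factor gives the transformed kernel an imaginary part of strict sign, at any coupling strength.
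In their problem this holds at every nonzero frequency.
In ours it holds on a half-line, so it is the limiting \emph{solution} that becomes analytic in a half-plane, now in the variable $t$.
The Volterra equation continues this solution into the opposite half-plane, and we compare the two continuations.
This comparison, in Section \ref{sec.rig}, is the new part of the paper.

Three ideas are borrowed from other work.
The use of limit trajectories, and of the fact that their spectrum lies in the gap, comes from \cite{KK07}.
Compactness is obtained by pairing two Duhamel formulas, as in \cite{Tao}.
Analyticity of nonradiating solutions was used by Costin, Costin, Lebowitz and Rokhlenko \cite{CCLR} for linear, time-periodic point interactions, and our counterexample is built on their example of incomplete ionization.

\subsection{Notations}

\begin{itemize}
\item We write $\|\cdot\|$ for the $L^2$-norm and $\scalar{u}{v} = \int u \bar v$, extended to the pairing of $H^1$ with $H^{-1}$.
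The Fourier transform is $\hat u(\xi) = \int e^{-ix\cdot\xi} u(x)\, dx$.
\item The relation $a \lesssim b$ means $a \leq Cb$. The constant may depend on $g$, $\rho$ and the solution.
\item $\Pi_\pm = \{ t \in \C : \pm \Im t > 0 \}$, and $h^*(t) = \overline{h(\bar t)}$.
\item The \emph{spectrum} $\spec h$ of a bounded function on $\R$, scalar or $H^1$-valued, is the support of its distributional Fourier transform. Thus $\spec e^{i\nu t} = \{\nu\}$.
\item $\mc{D} = \{ \varphi : \hat\varphi \in C_c^\infty(\R^d \setminus \{0\}) \}$. This space is dense in $L^2$ and in $H^1$.
\end{itemize}
A bounded continuous function on $\R$ has spectrum in $[0,\infty)$ if and only if it extends to a bounded continuous function on $\overline{\Pi}_+$ that is holomorphic in $\Pi_+$.
The extension has the same supremum.
For this and the other standard facts about $H^\infty(\Pi_+)$ that we use, see \cite[Chapter II]{Garnett}.

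\section{Basic properties of the equation}

\subsection{Nonlinearities and Well-Posedness}

We consider nonconstant functions $g : [0,\infty) \to \R$ of two types.
\begin{itemize}
\item[(G1)] $g$ extends to a meromorphic function on $\C$ with no pole on $[0,\infty)$.
\item[(G2)] $g(s) = \sum_{j=1}^J c_j s^{\alpha_j}$, with real $c_j \neq 0$ and $0 \leq \alpha_1 < \dots < \alpha_J$.
\end{itemize}
In case (P), we call $g$ \emph{admissible} if it is of type (G1) or (G2).
In case (E), we call $g$ admissible if it is a rational function of type (G1) or a single power $c s^\alpha$, $\alpha > 0$.
Polynomials, powers and the saturable nonlinearity $s/(1+s)$ are admissible in both cases.

Let $U(s) = \int_0^s g$. The Hamiltonian of \eqref{eq.main} is
\[ E(\psi) = \|\nabla\psi\|^2 - U(|\scalar{\psi}{\rho}|^2) . \]

\begin{proposition} \label{prop.wp}
Let $g$ be admissible and $\psi_0 \in H^1$.
Then \eqref{eq.main} has a unique maximal solution $\psi \in C([0,T); H^1)$, and $\|\psi_t\|$ and $E(\psi_t)$ are constant.
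The solution is global and bounded in $H^1$ in case (E).
The same is true in case (P) if $\limsup_{s \to \infty} U(s)/s^2 \leq 0$.
\end{proposition}

\begin{proof}
The map $z \mapsto U(|z|^2)$ is of class $C^2$.
In case (E), the nonlinearity is locally Lipschitz from $L^2$ to every $H^k$, so local existence and the conservation laws are standard.
In case (P), global existence, uniqueness and the conservation laws in $H^1$ are proved in \cite{KKwp} for $C^2$ potentials with $U(s) \leq A + Bs$; see also \cite{AT}.
Truncating $g$ for large $s$ gives the local statement in general.
The bounds follow from the conservation laws, since $|q| \leq \|\rho\| \|\psi\|$ in case (E) and $|q|^2 \leq \|\psi\| \|\nabla\psi\|$ in case (P).
\end{proof}

\subsection{The Volterra Equation}

Write $f = g(|q|^2) q$.
By a \emph{bounded solution} on an interval we mean a bounded, weakly continuous $H^1$-valued function that satisfies, in $H^{-1}$,
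\begin{equation} \label{eq.duhamel}
\psi_t = e^{i(t - t_0)\Delta} \psi_{t_0} + i \int_{t_0}^t f(s)\, e^{i(t-s)\Delta} \rho \, ds .
\end{equation}
Such a function is Lipschitz in $H^{-1}$, hence uniformly H\"older in $H^{3/4}$.
Since $\rho \in H^{-3/4}$, the functions $q$ and $f$ are bounded and uniformly continuous.

Pairing \eqref{eq.duhamel} with $\rho$ eliminates the field:
\begin{equation} \label{eq.volterra}
q(t) = \scalar{e^{i(t - t_0)\Delta} \psi_{t_0}}{\rho} + i \int_{t_0}^t K(t - s) f(s) \, ds .
\end{equation}
The memory kernel is
\begin{equation} \label{eq.kernel}
K(\tau) = \int_0^\infty e^{-i\tau\lambda} m(\lambda) \, d\lambda , \qquad
m(\lambda) = \frac{\lambda^{d/2 - 1}}{2 (2\pi)^d} \int_{\mathbb{S}^{d-1}} |\hat\rho(\sqrt\lambda\, \omega)|^2 \, d\omega .
\end{equation}
In both cases, \emph{$m$ is smooth and strictly positive on $(0,\infty)$}.
The kernel is holomorphic in $\Pi_-$ and continuous on $\overline{\Pi}_- \setminus \{0\}$, where
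\begin{equation} \label{eq.Kbound} |K(\tau)| \lesssim 1 + |\tau|^{-1/2} . \end{equation}
Indeed, $K(\tau) = (4\pi i \tau)^{-1/2}$ in case (P), while in case (E) all derivatives of $K$ are bounded and continuous on $\overline{\Pi}_-$.

The symbol of the integral operator in \eqref{eq.volterra} is
\[ G(\nu) = i \int_0^\infty e^{-i\nu\tau} K(\tau) \, d\tau = \int_0^\infty \frac{m(\lambda)}{\lambda + \nu} \, d\lambda , \qquad \Im \nu < 0 . \]
Its boundary value has imaginary part $\pi m(-\nu) > 0$ for $\nu < 0$, and is real for $\nu > 0$.
So the field radiates at negative frequencies only.

\subsection{Solitary Waves}

Let $\mc{S}$ be the set of $\phi \in H^1$ such that $e^{i\nu t}\phi$ solves \eqref{eq.main} for some $\nu \geq 0$.
Put $\Lambda = 1/G$.
This function is real analytic on $(0,\infty)$, with $\Lambda' > 0$.
If $0 \neq \phi \in \mc{S}$, $c = \scalar{\phi}{\rho}$ and $s = |c|^2$, then $c \neq 0$ and
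\begin{equation} \label{eq.soliton}
\phi = g(s)\, c\, (\nu - \Delta)^{-1} \rho , \qquad g(s) = \Lambda(\nu) .
\end{equation}
In particular, $s$ determines $\nu$, and it determines $\phi$ up to a phase.
For $\nu > 0$, Plancherel's theorem gives
\begin{equation} \label{eq.soliton_energy}
\|\phi\|^2 = s \Lambda'(\nu) , \qquad E(\phi) = s g(s) - U(s) - \nu \|\phi\|^2 .
\end{equation}
In case (P), we have $\Lambda(\nu) = 2\sqrt\nu$ and $\phi = c\, e^{-\sqrt\nu |x|}$.

\section{The Main Results} \label{sec.results}

\subsection{Nonradiating Solutions}

We call a bounded solution $\Psi$ on $\R$ \emph{nonradiating} if $\spec \Psi \subset [0,\infty)$.

\begin{thm} \label{thm.rig}
Assume (P) or (E), and let $g$ be admissible.
Then every nonradiating solution has the form $\Psi_t = e^{i\nu t}\phi$, with $\nu \geq 0$ and $\phi \in \mc{S}$.
\end{thm}

Theorem \ref{thm.rig} is proved in Section \ref{sec.rig}.
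The next result, proved in Appendix \ref{sec.breather}, shows that admissibility cannot be replaced by smoothness and strict monotonicity.

\begin{proposition} \label{prop.breather}
In case (P), there is a bounded $g \in C^\infty([0,\infty))$ with $g' > 0$ for which \eqref{eq.main} has a time-periodic nonradiating solution with $|q|$ not constant.
\end{proposition}

\subsection{Soliton Resolution}

Let $\|u\|_* = \|\nabla u\|$ if $d \leq 4$, and $\|u\|_* = \|u\|_{H^1}$ if $d \geq 5$.
Together with Proposition \ref{prop.wp}, the following theorem contains Theorem \ref{thm.res0}.

\begin{thm} \label{thm.res}
Assume (P) or (E), and let $g$ be admissible.
Suppose that the solution $\psi$ of Proposition \ref{prop.wp} is global and bounded in $H^1$.
\begin{itemize}
\item There are $\psi_+ \in H^1$ and $\phi_t \in \mc{S}$, with $\|\phi_t\| \leq \|\psi_0\|$, such that
\begin{equation} \label{eq.resolution}
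\lim_{t \to \infty} \| \psi_t - \phi_t - e^{it\Delta} \psi_+ \|_* = 0 .
\end{equation}
\item Unless we are in case (P) with $g(s) = bs$, $b > 0$, one can take $\phi_t = e^{i\theta(t)}\phi$ for a fixed $\phi \in \mc{S}$.
If $\phi \neq 0$, then $\theta(t)/t$ tends to its frequency $\nu$.
\end{itemize}
\end{thm}

Theorem \ref{thm.res} is proved in Section \ref{sec.res}.

\begin{remark}
The remainder in \eqref{eq.resolution} is bounded in $L^2$.
Hence it tends to zero in $L^p$ for $2 < p < 2d/(d-2)_+$, and uniformly if $d = 1$.
Since free waves tend to zero in $H^1_{\mathrm{loc}}$, global attraction to $\mc{S}$ follows for every admissible $g$.
\end{remark}

\begin{remark}
We obtain no rate of convergence.
For $d \leq 4$, we do not claim that the remainder tends to zero in $L^2$.
The exception in the second statement is the $L^2$-critical equation, for which all nonzero solitary waves have the same mass and energy.
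There we do not decide whether the frequency converges.
\end{remark}

\section{Proof of Theorem \ref{thm.rig}} \label{sec.rig}

\subsection{Setup and Outline} \label{sec.rig_intro}

Let $\Psi$ be nonradiating, and put
\[ Q(t) = \scalar{\Psi_t}{\rho} , \qquad F = g(|Q|^2) Q . \]
Clearly $\spec Q \subset \spec \Psi \subset [0,\infty)$. We first prove a converse.

\begin{lemma} \label{lem.spec}
Both $\spec \Psi$ and $\spec F$ are contained in $\spec Q$.
\end{lemma}

\begin{proof}
Let $\hat\eta \in C_c^\infty(\R \setminus \spec Q)$, and let $\Phi = \eta * \Psi$, the convolution being in time.
Then $\Phi$ is an entire $H^1$-valued function with spectrum in $[0,\infty)$, and
\[ i\dot\Phi_t = -\Delta\Phi_t - (\eta * F)(t)\, \rho , \qquad \scalar{\Phi_t}{\rho} = 0 , \qquad t \in \C . \]It follows that $\|\Phi_t\|$ is constant on $\R$ and that $\partial_y \|\Phi_{iy}\|^2 = 2 \|\nabla\Phi_{iy}\|^2$.
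On the other hand, $\|\Phi_{iy}\| \leq \sup_{\R} \|\Phi_t\| = \|\Phi_0\|$ for $y > 0$.
Hence $\nabla\Phi_{iy} = 0$ for all $y > 0$.
So $\Phi \equiv 0$, and the equation gives $\eta * F = 0$.
\end{proof}

If $Q \equiv 0$, the lemma gives $\Psi \equiv 0$, so we assume $Q \not\equiv 0$.
Both $Q$ and $F$ extend to functions in $H^\infty(\Pi_+)$ that are continuous on $\overline{\Pi}_+$.
In particular, the closed set $Z = \{ t \in \R : Q(t) = 0 \}$ has measure zero.
The quotient
\[ V = F/Q \]
is meromorphic in $\Pi_+$.
It is continuous at each point of $\R \setminus Z$, where it takes the \emph{real} value $g(|Q|^2)$.
By Schwarz reflection, $V$ extends to a meromorphic function on $\C \setminus Z$, with no poles on $\R \setminus Z$ and with $V^* = V$.

Our goal is to show that $V$ is constant. There are three steps.
\begin{enumerate}
\item With $f = VQ$, equation \eqref{eq.volterra} is linear in $Q$.
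It continues $Q$ into $\Pi_-$ up to the poles of $V$, and the relation $V = g(QQ^*)$ persists there.
\item At a pole, this relation prescribes the singularity of $Q$.
We show that the linear equation admits no such singularity.
The argument is different in cases (P) and (E).
\item Without poles, $V$ is entire, and Lemma \ref{lem.spec} shows that it is bounded.
\end{enumerate}

\subsection{Continuation to the Lower Half-Plane}

Fix $t_0 \in \R \setminus Z$.
Let $\Omega = \Omega(t_0)$ be the set of $t \in \overline{\Pi}_-$ such that $V$ is holomorphic at every point of the segment $[t_0, t]$.
This set is relatively open in $\overline{\Pi}_-$ and star-shaped with respect to $t_0$.

\begin{lemma} \label{lem.cont}
The function $Q$ continues analytically from $\Pi_+$, across $\Omega \cap \R$, to $\Omega$.
The continuation satisfies
\begin{equation} \label{eq.volterraC}
Q(t) = Q_{\mathrm{lin}}(t) + i \int_{[t_0, t]} K(t - s) V(s) Q(s) \, ds , \qquad
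Q_{\mathrm{lin}}(t) = \scalar{e^{i(t - t_0)\Delta} \Psi_{t_0}}{\rho} .
\end{equation}
\end{lemma}

\begin{proof}
For $\Im\tau \leq 0$, the operators $e^{i\tau\Delta}$ are contractions on $H^1$.
Thus $Q_{\mathrm{lin}}$ is continuous on $\overline{\Pi}_-$, holomorphic in $\Pi_-$, and bounded by
\begin{equation} \label{eq.A} A = \|\rho\|_{H^{-1}} \sup_{t \in \R} \|\Psi_t\|_{H^1} . \end{equation}
The integral operator in \eqref{eq.volterraC} is
\[ (Th)(t) = i (t - t_0) \int_0^1 K\big((1 - \sigma)(t - t_0)\big)\, (Vh)\big(t_0 + \sigma(t - t_0)\big) \, d\sigma . \]
It preserves the class of functions that are continuous on $\Omega$ and holomorphic in $\Omega \cap \Pi_-$.
By \eqref{eq.Kbound}, the sup norm of $T^n Q_{\mathrm{lin}}$ on a compact subset of $\Omega$ that is star-shaped about $t_0$ is at most $A C^n / \Gamma(1 + n/2)$.
So $\sum_n T^n Q_{\mathrm{lin}}$ solves \eqref{eq.volterraC} in this class.

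The same estimate gives uniqueness on the interval $\Omega \cap \R$.
There the original function $Q$ is a solution, by \eqref{eq.volterra}.
Morera's theorem completes the proof.
\end{proof}

On $\Omega$, we set
\[ F = VQ , \qquad w = Q Q^* . \]
Here $Q^*$ is the reflection of $Q|_{\overline{\Pi}_+}$.
It is therefore bounded and holomorphic in \emph{all} of $\Pi_-$.

For real $t$ near $t_0$ we have $w > 0$ and $V = g(w)$.
If $g$ is of type (G1), the identity theorem gives $V = g(w)$ on $\Omega \cap \Pi_-$.
If $g$ is of type (G2), we continue along paths that avoid the isolated zeros of $w$.
We find that $V = \sum_j c_j e^{\alpha_j \log w}$ near every other point, for some branch of the logarithm.
Since $|e^{\alpha_j \log w}| = |w|^{\alpha_j}$, it follows that
\begin{equation} \label{eq.wupper} |w| \lesssim 1 + |V|^{1/\alpha_J} \qquad \text{for type (G2)} . \end{equation}
For either type there are $s_0, C_0 > 0$, depending only on $g$, such that on $\Omega \cap \Pi_-$,
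\begin{equation} \label{eq.small} |w| \leq s_0 \quad \Longrightarrow \quad |V| \leq C_0 . \end{equation}

\begin{proposition} \label{prop.nopoles}
The function $V$ has no poles.
\end{proposition}

Suppose the contrary. By symmetry, there is a pole $t_1 \in \Pi_-$.
The poles are countable, so we can choose $t_0 \in \R \setminus Z$ such that $[t_0, t_1)$ contains none of them.
Write
\[ \tau = t - t_1 = r e^{i\vartheta} , \qquad \vartheta_0 = \arg(t_0 - t_1) \in (0, \pi) . \]
For small $\kappa > 0$, the sector
\[ \Sigma_\kappa = \{ 0 < r < \kappa , \ |\vartheta - \vartheta_0| < \kappa \} \]
lies in $\Omega \cap \Pi_-$, and $\sin\vartheta > 0$ on it.
Decreasing $\kappa$ and using \eqref{eq.small}, we have
\begin{equation} \label{eq.pole} |V| \gtrsim r^{-1} , \qquad |Q| = |w| / |Q^*| \gtrsim 1 \qquad \text{on } \Sigma_\kappa . \end{equation}
We derive a contradiction in each of the two cases.

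\subsection{The Point Case}

The idea is that $F$ behaves like half a derivative of $Q$, while a pole of $V$ costs at least a full derivative.

\subsubsection{Polynomial Growth}

We claim that $|w| \lesssim r^{-C}$ on a smaller sector.
For type (G2), this follows from \eqref{eq.wupper}.

For type (G1), let $k$ be the order of the pole.
Near $t_1$ we have $V = \zeta^{-k}$, where $\zeta$ is conformal and $\zeta(t_1) = 0$.
Hence $V$ is injective on $\Sigma_\kappa$ when $\kappa$ is small.
Since $V = g(w)$, so is $w$.
The Koebe--Bieberbach estimate for univalent functions gives
\[ |w''(t) / w'(t)| \leq 4 / \operatorname{dist}(t, \partial\Sigma_\kappa) \lesssim r^{-1} , \qquad t \in \Sigma_{\kappa/2} . \]
Integrating along rays from the arc $r = \kappa/2$ proves the claim.

The function $Q^*$ vanishes at $t_1$ to at most finite order.
Therefore $Q = w/Q^*$ and $F = VQ$ are also bounded by a power of $1/r$.

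\subsubsection{Improving the Exponent}

For $t \in \Omega \cap \Pi_-$, define
\[ \Psi_t = e^{i(t - t_0)\Delta} \Psi_{t_0} + i \int_{[t_0, t]} F(s)\, e^{i(t-s)\Delta} \delta \, ds . \]
For $z$ in bounded subsets of $\Pi_-$ we have $\| e^{iz\Delta}\delta \|_{H^1} \lesssim |\Im z|^{-3/4}$.
So $\Psi$ is holomorphic with values in $H^1$.
By \eqref{eq.volterraC}, $\Psi_t(0) = Q(t)$.
Taking the Fourier transform in $x$ shows that
\begin{equation} \label{eq.complexPDE} i\dot\Psi_t = -\partial_x^2 \Psi_t - F(t)\, \delta . \end{equation}

We draw two consequences. First, $\partial_r \Psi_t = e^{i\vartheta} \dot\Psi_t$, so that
\begin{equation} \label{eq.mass}
-\partial_r \|\Psi_t\|^2 \leq -2 \sin\vartheta\, \|\partial_x \Psi_t\|^2 + 2 |F||Q| \leq 2 |F||Q| .
\end{equation}
Second, $\partial_x^2 \Psi_t = -i\dot\Psi_t$ on each half-line, and $-F(t)$ is the jump of $\partial_x\Psi_t$ at $x = 0$.
The inequality $|u'(0)| \lesssim \|u\|^{1/4} \|u''\|^{3/4}$ on a half-line then yields
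\begin{equation} \label{eq.trace} |F(t)| \lesssim \|\Psi_t\|^{1/4} \|\dot\Psi_t\|^{3/4} . \end{equation}

By \eqref{eq.mass} and the polynomial growth of $FQ$, there is $b > 0$ such that
\begin{equation} \label{eq.b} \|\Psi_t\| \lesssim r^{-b} \end{equation}
on some sector $\Sigma_\kappa$.
We increase $b$, if necessary, so that $4b \notin \ZZ$.
Cauchy's estimate gives $\|\dot\Psi_t\| \lesssim r^{-b-1}$ on $\Sigma_{\kappa/2}$.
On this sector, \eqref{eq.trace} and the first bound in \eqref{eq.pole} imply
\begin{equation} \label{eq.FQ} |F| \lesssim r^{-b - 3/4} , \qquad |Q| = |F| / |V| \lesssim r^{-b + 1/4} . \end{equation}
If $b > 1/4$, integrating \eqref{eq.mass} from the arc $r = \kappa/2$ gives $\|\Psi_t\|^2 \lesssim r^{-2b + 1/2}$.
This is \eqref{eq.b} with $b - 1/4$ in place of $b$.

After finitely many steps we have $0 < b < 1/4$.
Then \eqref{eq.FQ} shows that $Q \to 0$ as $r \to 0$, which contradicts \eqref{eq.pole}.

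\subsection{The Extended Case}

Now the kernel is smooth, and a power singularity of $Q$ is compatible with the equation at leading order.
We use all orders of its expansion.

If $g$ is rational, the relation $g(w) = V$ is an algebraic equation for $w$, with coefficients meromorphic at $t_1$.
So $w$ is given on a small sector by a convergent Puiseux series in $\tau$.
If $g(s) = cs^\alpha$, then $w = (V/c)^{1/\alpha}$ is a real power of $\tau$ times a function holomorphic at $t_1$.
In either case, $Q = w/Q^*$ and $F = VQ$ are finite sums of real powers of $\tau$ times convergent power series.

Let $a$ be the smallest exponent that occurs in $F$.
By \eqref{eq.pole}, $a \leq -1$.
Since $Q = F/V$, the terms of $F$ and $Q$ with exponents in $a + \ZZ$ form series
\[ \sum_{n \geq 0} F_n \tau^{a + n} \qquad \text{and} \qquad \sum_{n \geq 0} Q_n \tau^{a + 1 + n} , \]
where $F_0 \neq 0$ and $|F_n| + |Q_n| \leq C^{n+1}$.

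Fix $n \geq 0$, and differentiate \eqref{eq.volterraC} $n + 2$ times along the segment $(t_0, t_1)$:
\[ Q^{(n+2)} - i \sum_{l=0}^{n+1} K^{(l)}(0)\, F^{(n+1-l)} = Q_{\mathrm{lin}}^{(n+2)} + i \int_{[t_0,t]} K^{(n+2)}(t - s) F(s) \, ds . \]
The right side is $O(r^a)$ as $t \to t_1$.
The left side has a convergent expansion in real powers of $\tau$, so its coefficient of $\tau^{a-1}$ must vanish.
Set $\gamma_0 = 1$ and $\gamma_j = (a+1)(a+2)\cdots(a+j)$.
After division by $a$, we obtain
\begin{equation} \label{eq.recursion}
\gamma_{n+1} Q_n = i \sum_{j=0}^n \gamma_j F_j\, K^{(n-j)}(0) .
\end{equation}

Let $x_n = |K^{(n)}(0)| / n!$.
We have $|\gamma_j| \leq (1 + |a|)^j j!$ and $j!\,(n-j)! \leq n!$.
Solving \eqref{eq.recursion} for the term $j = 0$ therefore gives
\[ x_n \leq C_1^{n+1} + \sum_{j=1}^n C_1^{j} x_{n-j} , \]
with $C_1$ independent of $n$.
By induction, $x_n \leq 2^n C_1^{n+1}$.

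By \eqref{eq.kernel}, $|K^{(n)}(0)| = \int \lambda^n m(\lambda) \, d\lambda$.
Summing over $n$, we find that
\[ \int_{\R^d} e^{\epsilon |\xi|^2} |\hat\rho(\xi)|^2 \, d\xi < \infty \qquad \text{for } 0 < \epsilon < (2C_1)^{-1} . \]
Hence $\rho$ is real analytic.
This is impossible, because $\rho$ is nonzero and has compact support.
Proposition \ref{prop.nopoles} is proved.

\subsection{Completion of the Proof}

\begin{lemma} \label{lem.entire}
The functions $V$ and $Q$ are entire.
\end{lemma}

\begin{proof}
Let $t_* \in Z$, and let $A$ be as in \eqref{eq.A}.
Since $Q^*$ is continuous on $\overline{\Pi}_-$ and vanishes at $t_*$, there is $y_0 \in (0,1)$ such that
\[ |Q^*(t_0 - iy)| \leq \frac{s_0}{2A} \qquad \text{for } |t_0 - t_*| \leq y_0 , \quad 0 \leq y \leq y_0 . \]
Take such a real $t_0$ outside $Z$.
By Proposition \ref{prop.nopoles}, $\Omega(t_0)$ contains the vertical segment below $t_0$.
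As long as $|Q| \leq 2A$ on this segment, \eqref{eq.small} gives $|V| \leq C_0$.
Then \eqref{eq.volterraC} and \eqref{eq.Kbound} give
\[ |Q(t_0 - iy)| \leq A + C A \sqrt y , \]
with $C$ independent of $t_0$.
Decrease $y_0$ so that $C\sqrt{y_0} < 1$.
By continuity, $|Q| < 2A$ and $|V| \leq C_0$ on the whole segment $0 < y \leq y_0$.

Since $\R \setminus Z$ is dense and $V^* = V$, the function $V$ is bounded near $t_*$.
Closed sets of zero length are removable for bounded holomorphic functions, so $V$ is entire.
Lemma \ref{lem.cont} now applies with $\Omega = \overline{\Pi}_-$, and $Q$ is entire.
\end{proof}

Consider the inner--outer factorization of $Q \in H^\infty(\Pi_+)$.
Because $Q$ is holomorphic across $\R$, its singular measure has no mass on $\R$.
Thus
\[ Q(t) = e^{i\nu_0 t} B(t)\, Q_{\mathrm{out}}(t) , \]
where $\nu_0 \geq 0$, $B$ is a Blaschke product and $Q_{\mathrm{out}}$ is outer.
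In particular, $\spec Q \subset [\nu_0, \infty)$.
By Lemma \ref{lem.spec}, $e^{-i\nu_0 t} F \in H^\infty(\Pi_+)$.
Since $V$ has no poles, this function is divisible by $B$.

It follows that $V = h / Q_{\mathrm{out}}$ with $h \in H^\infty(\Pi_+)$.
On $\R$ we have $|h| \leq C |Q_{\mathrm{out}}|$ almost everywhere, because $V = g(|Q|^2)$ is bounded there.
As $Q_{\mathrm{out}}$ is outer, the inequality extends to $\Pi_+$.
So $V$ is bounded on $\C$, and by Liouville's theorem it is a real constant.

Let $H$ be the self-adjoint operator with quadratic form $\|\nabla u\|^2 - V |\scalar{u}{\rho}|^2$ on $H^1$.
We have shown that $i\dot\Psi_t = H\Psi_t$ in $H^{-1}$, so $\Psi_t = e^{-itH}\Psi_0$.
Since $\spec\Psi \subset [0,\infty)$, the vector $\Psi_0$ lies in the spectral subspace of $H$ for $(-\infty, 0]$.
This subspace has dimension at most one, because the form is strictly positive at every $u \neq 0$ with $\scalar{u}{\rho} = 0$.
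Hence $H\Psi_0 = -\nu\Psi_0$ for some $\nu \geq 0$.
This proves Theorem \ref{thm.rig}. \qed

\section{Proof of Theorem \ref{thm.res}} \label{sec.res}

\subsection{Setup and Outline of Proof} \label{sec.res_intro}

For $\varphi \in \mc{D}$, let $k_\varphi(s) = \scalar{e^{-is\Delta}\rho}{\varphi}$.
This is a Schwartz function of $s$, by Lemma \ref{lem.decay}.
Equation \eqref{eq.duhamel} gives
\[ \scalar{e^{-it\Delta}\psi_t}{\varphi} = \scalar{\psi_0}{\varphi} + i \int_0^t f(s) k_\varphi(s) \, ds . \]
The right side converges as $t \to \infty$, because $f$ is bounded.
Since $\psi$ is bounded in $H^1$, it follows that $e^{-it\Delta}\psi_t$ has a weak limit $\psi_+$ in $H^1$.

Put $v_t = \psi_t - e^{it\Delta}\psi_+$ and $u = \psi_0 - \psi_+$.
Then $v$ has a retarded and an advanced representation:
\begin{align}
\label{eq.ret} v_t &= e^{it\Delta} u + i \int_{-t}^0 f(t + \sigma)\, e^{-i\sigma\Delta}\rho \, d\sigma , \\
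\label{eq.adv} \scalar{v_t}{\varphi} &= -i \int_0^\infty f(t + s) k_\varphi(s) \, ds , \qquad \varphi \in \mc{D} .
\end{align}
The proof has three steps.
\begin{enumerate}
\item Pairing the two representations shows that $v_t$ has limit trajectories.
\item Subtracting them isolates the imaginary part of the symbol $G$.
Its strict positivity shows that the limit trajectories are nonradiating, so that Theorem \ref{thm.rig} applies.
\item Conservation of energy singles out one orbit of solitary waves.
\end{enumerate}

\subsection{Limit Trajectories}

\begin{lemma} \label{lem.compact}
Every sequence of times tending to infinity has a subsequence $t_n$ with the following property.
There is a bounded solution $\Psi$ on $\R$ such that, for each $t \in \R$,
\[ \psi_{t_n + t} \rightharpoonup \Psi_t \ \text{ in } H^1 , \qquad \| v_{t_n + t} - \Psi_t \|_* \to 0 . \]
Moreover, $q(t_n + \cdot) \to Q = \scalar{\Psi}{\rho}$ locally uniformly.
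\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, we may assume that $q(t_n + \cdot)$ converges locally uniformly to some function $Q$.
Then $f(t_n + \cdot) \to F = g(|Q|^2) Q$.

Choose a real $\chi \in C_c^\infty(0,\infty)$ with $\sum_{j \in \ZZ} \chi(2^{-j}\lambda)^2 = 1$ for $\lambda > 0$, and set
\begin{equation} \label{eq.Kj}
P_j = \chi(-2^{-j}\Delta) , \qquad K_j(\tau) = \int_0^\infty e^{-i\tau\lambda} \chi(2^{-j}\lambda)^2 m(\lambda) \, d\lambda .
\end{equation}
We use \eqref{eq.ret} for $v_t$, and \eqref{eq.adv} for $v_{t'}$ with $\varphi = e^{-i\sigma\Delta} P_j^2 \rho \in \mc{D}$.
This gives
\begin{equation} \label{eq.double}
\begin{aligned}
\scalar{P_j v_{t'}}{P_j v_t} &= \scalar{v_{t'}}{e^{it\Delta} P_j^2 u} \\
&\quad - \int_{-t}^0 \int_0^\infty f(t' + s) \overline{f(t + \sigma)}\, K_j(\sigma - s) \, ds \, d\sigma .
\end{aligned}
\end{equation}

For $\varphi \in \mc{D}$, \eqref{eq.adv} yields $|\scalar{v_{t'}}{e^{it\Delta}\varphi}| \lesssim \int_t^\infty |k_\varphi|$.
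By density, the first term on the right of \eqref{eq.double} tends to zero as $t \to \infty$, uniformly in $t'$.
The integrand in the second term is dominated by a multiple of $|K_j(\sigma - s)|$.
By Lemma \ref{lem.decay}, this is integrable over $\sigma < 0 < s$.
Hence, for each fixed $t$, the numbers $\scalar{P_j v_{t_l + t}}{P_j v_{t_n + t}}$ have a limit as $l, n \to \infty$ jointly.
So $P_j v_{t_n + t}$ is a Cauchy sequence in $L^2$.

Taking $t' = t$ in \eqref{eq.double} and using Lemma \ref{lem.decay} again, we get
\[ \sup_{t \geq 0} \|P_j v_t\|^2 \lesssim \|P_j u\|^2 + \begin{cases} 2^{-3j/2} & j \geq 0 , \\ 2^{(d-4)j/2} & j < 0 . \end{cases} \]
Thus $\sum_{j > J} 2^j \|P_j v_t\|^2 \to 0$ as $J \to \infty$, uniformly in $t$.
The same holds for $\sum_{j < -J} 2^j \|P_j v_t\|^2$, since $v$ is bounded in $L^2$.
If $d \geq 5$, it also holds for $\sum_{j < -J} \|P_j v_t\|^2$.

It follows that $v_{t_n + t}$ converges to some $\Psi_t$, weakly in $H^1$ and in the norm $\|\cdot\|_*$.
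Since $e^{it\Delta}\psi_+ \rightharpoonup 0$ as $t \to \infty$, we also have $\psi_{t_n + t} \rightharpoonup \Psi_t$.
In particular, $Q(t) = \scalar{\Psi_t}{\rho}$.
Passing to the limit in \eqref{eq.duhamel} shows that $\Psi$ is a bounded solution.
\end{proof}

\begin{lemma} \label{lem.nonrad}
The solution $\Psi$ in Lemma \ref{lem.compact} is nonradiating.
\end{lemma}

\begin{proof}
Let $\varphi \in \mc{D}$. In the limit, \eqref{eq.ret} and \eqref{eq.adv} become
\begin{equation} \label{eq.both}
\scalar{\Psi_t}{\varphi} = i \int_{-\infty}^0 F(t + s) k_\varphi(s) \, ds = -i \int_0^\infty F(t + s) k_\varphi(s) \, ds .
\end{equation}
Hence $\int_\R F k_\varphi = 0$.
Let $h \in C_c^\infty(0,\infty)$ be real.
Because $m$ is smooth and strictly positive, $\varphi = (h/m)(-\Delta)\rho$ belongs to $\mc{D}$.
For this choice,
\[ k_\varphi(s) = \int_0^\infty e^{is\lambda} h(\lambda) \, d\lambda . \]
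As $h$ is arbitrary, the Fourier transform of $F$ vanishes on $(-\infty, 0)$.

For every $\varphi \in \mc{D}$, \eqref{eq.both} expresses $\scalar{\Psi_t}{\varphi}$ as the convolution of $F$ with an integrable function.
Therefore $\spec\Psi \subset \spec F \subset [0,\infty)$.
\end{proof}

\subsection{Completion of the Proof of Theorem \ref{thm.res}}

We combine Lemmas \ref{lem.compact} and \ref{lem.nonrad} with Theorem \ref{thm.rig}.
Every sequence of times tending to infinity has a subsequence along which $\|v_{t_n} - \phi\|_* \to 0$, for some $\phi \in \mc{S}$.
This $\phi$ is the weak limit of $\psi_{t_n}$, so $\|\phi\| \leq \|\psi_0\|$.
This proves the first statement.

Along such a subsequence, $q(t_n) \to \scalar{\phi}{\rho}$ and $e^{it_n\Delta}\psi_+ \rightharpoonup 0$.
Conservation of energy then gives
\begin{equation} \label{eq.energy} E(\phi) = E(\psi_0) - \|\nabla\psi_+\|^2 . \end{equation}
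The right side does not depend on the subsequence.

The limit points of $|q(t)|^2$ as $t \to \infty$ form a compact interval $I$.
Each $s \in I$ belongs to a profile $\phi \in \mc{S}$ that satisfies \eqref{eq.energy}.
Suppose that $I$ has positive length.
Since $g$ is real analytic and nonconstant on $(0,\infty)$, the relation $g(s) = \Lambda(\nu)$ in \eqref{eq.soliton} is a diffeomorphism between some subinterval of $I$ and an interval of frequencies $\nu > 0$.

Let $M(\nu) = \|\phi\|^2$ on this interval. By \eqref{eq.soliton_energy} and \eqref{eq.energy},
\[ 0 = \frac{d}{d\nu} E(\phi) = s\Lambda'(\nu) - M(\nu) - \nu M'(\nu) = -\nu M'(\nu) . \]
So $M$ is a positive constant, $s = M/\Lambda'(\nu)$, and
\begin{equation} \label{eq.exceptional} g\big( M / \Lambda'(\nu) \big) = \Lambda(\nu) . \end{equation}
Both sides are real analytic, so \eqref{eq.exceptional} holds for all $\nu > 0$.
\begin{itemize}
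\item In case (P), $\Lambda(\nu) = 2\sqrt\nu$, and \eqref{eq.exceptional} says that $g(s) = 2s/M$. This is the excluded case.
\item In case (E), $\Lambda(\nu) \to \infty$ and $\Lambda'(\nu) \to \|\rho\|^{-2}$ as $\nu \to \infty$.
The left side of \eqref{eq.exceptional} stays bounded while the right side does not, which is absurd.
\end{itemize}

Thus $|q(t)|^2$ has a limit $s_\infty$, and all limit profiles agree up to a phase.
If $s_\infty = 0$, they are zero.
Otherwise, let $\phi$ be the one with $\scalar{\phi}{\rho} = \sqrt{s_\infty}$, and let $\theta(t)$ be a continuous argument of $q(t)$ for large $t$.
Arguing by subsequences, we see that \eqref{eq.resolution} holds with $\phi_t = e^{i\theta(t)}\phi$.
In the same way, $q(t + \tau)/q(t) \to e^{i\nu\tau}$ uniformly for $\tau \in [0,1]$.
Hence $\theta(t+1) - \theta(t) \to \nu$, and so $\theta(t)/t \to \nu$. \qed

\appendix

\section{Decay Estimates}

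As in \cite[Appendix B.2]{EFGSS}, decay in time comes from integration by parts in the radial frequency variable.

\begin{lemma} \label{lem.decay}
For $\varphi \in \mc{D}$, the function $k_\varphi$ is a Schwartz function.
The kernels \eqref{eq.Kj} satisfy
\[ \int_\R |\tau|\, |K_j(\tau)| \, d\tau \lesssim \begin{cases} 2^{-3j/2} & j \geq 0 , \\ 2^{(d-4)j/2} & j < 0 . \end{cases} \]
\end{lemma}

\begin{proof}
In polar coordinates with $\lambda = |\xi|^2$, we have $k_\varphi(s) = \int e^{is\lambda} h(\lambda) \, d\lambda$ for some $h \in C_c^\infty(0,\infty)$.
This proves the first claim.

Let $\beta = -1/2$ if $j \geq 0$, and $\beta = d/2 - 1$ if $j < 0$.
In both cases (P) and (E), \eqref{eq.kernel} gives $|m^{(l)}(\lambda)| \lesssim \lambda^{\beta - l}$ on the support of $\chi(2^{-j}\,\cdot)$, for $0 \leq l \leq 3$.
Integrating by parts up to three times, we get
\[ |K_j(\tau)| \lesssim 2^{(\beta + 1)j} (1 + 2^j |\tau|)^{-3} . \]
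Hence the integral is $\lesssim 2^{(\beta - 1)j}$.
\end{proof}

\section{Proof of Proposition \ref{prop.breather}} \label{sec.breather}

We first choose a real periodic coefficient $V(t)$ with poles, as in \cite{CCLR}, and solve the linear equation.
We then read off $g$ from the solution.

Let $z = e^{it}$, and let $h(z) = \sum_{n \geq 0} h_n z^n$ be holomorphic in $|z| < 2$, with real coefficients.
Put $d_n = 2\sqrt{n+1} - 2$, $c_n = d_n h_n$ and $c(z) = \sum_{n \geq 1} c_n z^n$.
The function
\[ \Psi_t(x) = \sum_{n \geq 0} h_n\, e^{i(n+1)t} e^{-\sqrt{n+1}\, |x|} \]
has spectrum in $[1,\infty)$.
It solves $i\dot\Psi_t = -\partial_x^2\Psi_t - F\delta$, with $Q = \Psi_t(0) = zh$ and $F = z(2h + c)$.

For small $\epsilon > 0$, we seek $h$ and $\mu > 0$ such that $F = VQ$, where
\[ V(t) = 2 + \frac{\mu}{1 + \epsilon^2 - 2\epsilon\cos t} . \]
This means $(1 + \epsilon^2 - \epsilon z - \epsilon z^{-1})\, c = \mu h$.
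Since $c_0 = 0$, it is equivalent to
\[ \mu h_0 = -\epsilon c_1 , \qquad (J_\epsilon c)_n := (1 + \epsilon^2) c_n - \epsilon (c_{n-1} + c_{n+1}) = \mu\, c_n / d_n , \quad n \geq 1 . \]

We work in the space of sequences with $\sum_{n \geq 1} 4^n |c_n|^2 < \infty$.
Let $D$ be multiplication by $1/d_n$.
The second equation says that $c$ is an eigenvector of $J_\epsilon^{-1} D$ with eigenvalue $1/\mu$.
This operator is real and analytic in $\epsilon$ near $0$.
At $\epsilon = 0$, it has the simple isolated eigenvalue $1/d_1$.
Analytic perturbation theory gives a real solution with $h_1 = 1$, $\mu = d_1 + O(\epsilon)$ and
\[ h(z) = z + \epsilon (\beta z^2 - 1) + O(\epsilon^2) , \qquad \beta = \frac{d_1}{d_2 - d_1} = \frac{\sqrt2 - 1}{\sqrt3 - \sqrt2} > 1 , \]
locally uniformly in $|z| < 2$.

The function $h(z) h(1/z)$ is holomorphic in an annulus and invariant under $z \mapsto 1/z$.
It is therefore a holomorphic function of $(z + 1/z)/2$ in a fixed neighborhood of $[-1,1]$.
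Consequently,
\[ |Q(t)|^2 = 1 + 2\epsilon (\beta - 1) \cos t + O(\epsilon^2) , \]
and this expansion may be differentiated with respect to $\cos t$.
For small $\epsilon > 0$, both $|Q|^2$ and $V$ are smooth functions of $\cos t \in [-1,1]$ with positive derivative.
Thus $V = g(|Q|^2)$, where $g$ is smooth and $g' > 0$ on a compact subinterval of $(0,\infty)$.
Any bounded smooth extension of $g$ to $[0,\infty)$ with $g' > 0$ has the required property. \qed

\end{document}
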